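\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Qpp}{\mathbf{Q}_{p^2}}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Qpbar}{\overline{\mathbf{Q}}_p}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\Bt}{\widetilde{\mathbf{B}}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\diam}[1]{\langle #1\rangle}
\newcommand{\indpp}{\operatorname{Ind}_{\Qpp}^{\Qp}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
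\newtheorem{coro}[theo]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\title{$p$-adic limits of crystalline and trianguline representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{11F80, 11F85, 11S20, 12H25}
\keywords{$(\varphi,\Gamma)$-modules, crystalline representations, trianguline representations, infinite fern, generic disc, $p$-adic exponents, small divisors}

\begin{document}

\begin{abstract}
For $p$ odd, we determine which two-dimensional representations of $\Gal(\Qpbar/\Qp)$ are $p$-adic limits of crystalline representations, and which are $p$-adic limits of trianguline representations. Both answers are given by the invariant sections of the $(\phi,\Gamma)$-module on Dwork's generic disc.
\end{abstract}

\maketitle
\tableofcontents

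\section*{Introduction}

Crystalline representations are Zariski dense in the deformation spaces of $G=\Gal(\Qpbar/\Qp)$. This was proved by Colmez \cite{Col} and Kisin \cite{K10} in dimension $2$, and extended in \cite{Che}, \cite{Nak} and \cite{BIP}. Much less is known about their closure for the $p$-adic topology. If the Hodge--Tate weights stay bounded, then a limit of crystalline representations is crystalline, by Berger's theorem \cite{B04}. If they do not, new representations appear. Many trianguline ones are limits, as the infinite fern of \cite{Col} and \cite{K10} shows, and the semistable case is worked out in \cite{CGY}. Berger's dihedral representations $\indpp(\omega_2^r\diam{\cdot}_2^s)$, with $s\in\Zp$, are limits as well. This is how their $(\phi,\Gamma)$-modules are computed in \cite{B09}, where it is also shown that most of them are not trianguline. For modular forms, Coleman and Stein \cite{CS} asked which eigenforms are limits of eigenforms of finite slope, and gave examples and a counterexample (see also \cite{Con}).

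In this article we find all the limits of crystalline representations, and all the limits of trianguline representations, in dimension $2$. The first result gives the exact range of the interpolation method of \cite{B09}, and the second describes the $p$-adic closure of the local infinite fern. We assume that $p$ is odd. There is no hypothesis on the reduction modulo $p$ or on the field of coefficients.

Here are the definitions that we need. Representations have coefficients in finite extensions of $\Qp$, and $V_j\to V$ means that, in suitable bases, the homomorphisms $G\to\GL_d(\Qpbar)$ converge uniformly. Let $D(V)$ be the $(\phi,\Gamma)$-module of $V$ over the Robba ring $\calR$. It is a vector bundle on an annulus $r\leq|X|<1$. For $r\leq\rho<1$, let $\xi$ be a generic point of radius $\rho$ in a large valued field $\Omega$, and let $\calA_\rho$ be the ring of analytic functions on the disc $|X-\xi|<\rho$. This disc is stable under the pro-$p$ subgroup $\Gamma_1$ of $\Gamma$, and we put
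\[ S_\rho(V)=(\calA_\rho\otimes D(V))^{\Gamma_1}. \]
This $\Omega$-vector space has dimension at most $\dim V$. It is the analogue on the generic disc of $\mathrm{D}_{\mathrm{cris}}(V)=D(V)[1/t]^\Gamma$, where $t=\log(1+X)$.

\begin{thmA}
A two-dimensional representation $V$ is a limit of crystalline representations if and only if its Sen weights belong to $\Zp$ and $\dim S_\rho(V)=2$ for all $\rho$ close to $1$.
\end{thmA}

This is theorem \ref{cris}. A two-dimensional representation is trianguline exactly when one of its twists has a crystalline period (see \cite{K03} and \cite{Col}). Our second result (theorem \ref{tri}) has the same form.

\begin{thmB}
A two-dimensional representation is a limit of trianguline representations if and only if it has a twist $V$ such that $0$ is a Sen weight of $V$ and $S_\rho(V)\neq0$ for all $\rho$ close to $1$.
\end{thmB}

Neither criterion involves $\phi$. As an application (corollary \ref{dih}), the family of \cite{B09} cannot be enlarged.

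\begin{corC}
A representation induced from a character of $\Gal(\Qpbar/\Qpp)$ is a limit of trianguline representations if and only if it is a twist of some $\indpp(\omega_2^r\diam{\cdot}_2^s)$ with $s\in\Zp$.
\end{corC}

For instance, if $s\in\overline{\ZZ}_p\setminus\Zp$, then $\indpp(\diam{\cdot}_2^s)$ is not a limit of representations coming from overconvergent eigenforms of finite slope, whatever their levels.

The necessity of the conditions is the easy direction. For the converse, we first show that $V$ is trianguline as soon as $\Gamma$ has a suitable eigenline on one thin annulus. We then show that, on such an annulus, the action of $\Gamma$ is extremely close to an action which has this property. This rests on the exponents of Christol and Mebkhout \cite{CM}, as constructed by Dwork \cite{Dw}. The exponents may be Liouville numbers, and we get around this by working only at scales where they are not resonant. Finally, a Newton iteration with small divisors extends the new action to a $(\phi,\Gamma)$-module close to $D(V)$. This step is modelled on the reducibility theory of quasi-periodic differential equations in \cite{DS} and \cite{Eli}.

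The conditions of theorem A are necessary in every dimension, but our proof of the converse uses an Euler characteristic count which is special to dimension $2$. Are they sufficient in general? Our approximations are also purely local. If $V$ comes from a $p$-adic eigenform, can they be taken to come from eigenforms of the same tame level?

\section{Periods on the generic disc}

Let $E$ be the field of coefficients, which we enlarge when convenient. Let $\chi$ be the cyclotomic character, $\diam{\chi}$ its projection to $1+p\Zp$, and $\gamma$ a topological generator of $\Gamma$. The weight of a character $\delta$ of $\Gamma$ is $\log\delta(\gamma)/\log\chi(\gamma)$.

If $I\subset(0,1)$ is an interval, then $\calR_I$ denotes the ring of Laurent series over $E$ which converge for $|X|\in I$. It has Gauss norms $|\cdot|_\rho$, whose maximum is written $|\cdot|_I$ if $I$ is closed. We put $I'=I^{1/p}$. A $(\phi,\Gamma)$-module $D$ over $\calR$ is defined over $[r,1)$ for some $r$, and gives free $\calR_I$-modules $D_I$ for $I\subset[r,1)$, with $D_{I'}=\calR_{I'}\otimes_\phi D_I$. We define norms on $D_I$ by choosing a basis.

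If $I$ is closed, there is an integer $k=(p-1)p^s$ such that $\gamma^k-1$ has norm at most $1/p$ on $D_I$, for each of the norms $|\cdot|_\rho$. As in \cite{B02}, we put $\nabla=\log(\gamma^k)/\log\chi(\gamma^k)$. On $\calR_I$, we have $\nabla=t(1+X)d/dX$. Every $\gamma$-semilinear map close enough to $\gamma$ again defines a continuous action of $\Gamma$, the same $k$ works for it, and $\nabla$ varies continuously. Expanding the logarithm gives
\begin{equation}\label{xi}
\nabla=(\gamma-1)\,\Xi,
\end{equation}
where $\Xi$ is bounded uniformly in $\rho\in I$ and under small perturbations of $\gamma$. A radius is \emph{critical} if it is the absolute value of a zero of $t$. If $I$ contains one critical radius, then the Sen weights of $D$ are the eigenvalues of $\nabla$ on $D_I/t$.

Let $\Omega\supset\Qpbar$ be an algebraically closed and spherically complete field which contains, for each $\rho$, an element $\xi$ such that $|\xi-a|=\max(\rho,|a|)$ for all $a\in\Qpbar$. If $\rho\in I$, a nonzero $f\in\calR_I$ has constant absolute value $|f|_\rho$ on the disc $|X-\xi|<\rho$. In particular $t$ is a unit of $\calA_\rho$. Let
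\[ \Sol_\rho(D)=(\calA_\rho\otimes D_I)^{\nabla=0}. \]
We say that $D$ is \emph{solvable at $\rho$} if the dimension of this space is the rank of $D$. The disc is a union of $\Gamma_1$-stable closed discs, on each of which the $\Omega$-linear action of $\Gamma_1$ is locally analytic with derivative $\nabla$. Hence $\Gamma_1$ acts on $\Sol_\rho(D)$ through a finite quotient, and $S_\rho(V)=\Sol_\rho(D(V))^{\Gamma_1}$.

Suppose that $V_j\to V$. For $j$ large, the $V_j$ are points of an affinoid neighbourhood of $V$ in a framed deformation space. By \cite[th\'eor\`eme 4.2.9]{BC}, the $D(V_j)$ are specializations of a family defined over a fixed interval $[r,1)$. For each closed $I\subset[r,1)$, the matrices of $\gamma$ and of $\nabla$ on $D(V_j)_I$ therefore converge, in suitable bases, to those on $D(V)_I$.

\begin{lemm}\label{closed}
Suppose that $V_j\to V$, that $\rho\geq r$, and that every $D(V_j)$ is solvable at $\rho$. Then so is $D(V)$, and $\Gamma_1$ acts trivially on $\Sol_\rho(D(V))$ if and only if it acts trivially on $\Sol_\rho(D(V_j))$ for all large $j$.
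\end{lemm}

\begin{proof}
Let $d=\dim V$ and let $Y_j$ be the fundamental solution matrix with $Y_j(\xi)=1$. By the theorem of Dwork and Robba \cite{DR}, the coefficient of $(X-\xi)^n$ in $Y_j$ has norm at most $C(1+n)^{d-1}\rho^{-n}$, where $C$ only depends on $\rho$, on $d$ and on a bound for the matrix of the connection. Each coefficient converges as $j\to\infty$. Hence $Y_j$ converges, uniformly on smaller discs, to a fundamental solution for $D(V)$. A generator $g$ of $\Gamma_1$ acts on the solutions by the matrices $\Mat_j(g)(\xi)\,Y_j(g(\xi))$, which converge to the corresponding matrix for $V$. They have finite order, and a matrix of finite order which is close enough to $1$ equals $1$.
\end{proof}

\begin{prop}\label{nec}
Let $V$ be a representation of any dimension $d$.
\begin{enumerate}
\item If $V$ is a limit of crystalline representations, then its Sen weights belong to $\Zp$ and $\dim S_\rho(V)=d$ for $\rho$ close to $1$.
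\item If $V$ is a limit of trianguline representations, then after a twist, $0$ is a Sen weight of $V$ and $S_\rho(V)\neq0$ for $\rho$ close to $1$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $V_j\to V$ and $D_j=D(V_j)$. The left inverse $\psi$ of $\phi$ maps $D_{j,[\rho^{1/p},1)}$ to $D_{j,[\rho,1)}$ if $\rho\geq r$. A finite-dimensional $\phi$-stable subspace of $D_j$ is equal to its image under $\psi$, so it is contained in $D_{j,[r,1)}$.

In case (1), we apply this to $t^n\mathrm{D}_{\mathrm{cris}}(V_j)$ with $n$ large, and get $\dim S_\rho(V_j)=d$ for $\rho\geq r$. We conclude by lemma \ref{closed} and the continuity of the Sen polynomial.

In case (2), let $f_j\in D_{j,[r,1)}$ be an eigenvector of $\phi$ and $\Gamma$ which generates the first step of a triangulation, and let $\delta_j$ be the character by which $\Gamma$ acts on it. Its weight $\kappa_j$ is a Sen weight of $V_j$, and $\delta_j(\gamma)^k=\exp(\kappa_j\log\chi(\gamma^k))$ with $k$ independent of $j$. Along a subsequence, $\delta_j$ therefore converges to a character whose weight is a Sen weight of $V$. After twisting, we can assume that all these characters are trivial.

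Fix $\rho\geq r$. Multiplying by elements of $\Omega$ and extracting again, we can assume that the coordinates of $f_j$ are power series in $(X-\xi)/\xi$ with coefficients bounded by $1$, and that a fixed coordinate takes the value $1$ at $\xi$. Since $\Omega$ is spherically complete, the Hahn--Banach theorem extends $\lim$ to a linear form of norm $1$ on bounded sequences. Applying it to each coefficient of the $f_j$ gives a nonzero $f\in\calA_\rho\otimes D(V)_I$, where $I\ni\rho$. If $g\in\Gamma_1$, then each coefficient of $g(f_j)$ is a linear combination of the coefficients of $f_j$, whose weights form a null sequence and converge uniformly as $j\to\infty$. Hence $g(f_j)=f_j$ implies $g(f)=f$.
\end{proof}

\section{Gluing $(\phi,\Gamma)$-modules}

An interval $I=[a,b]$, with $a<b$ close to $1$, is \emph{regular} if it contains no critical radius. In this case we always write $J=[a,b^{1/p}]$. The disjoint intervals $I$ and $I'$ lie at the two ends of $J$, and $J$ contains exactly one critical radius.

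A \emph{patch} is a free $\calR_J$-module $M$ of finite rank with a continuous semilinear action of $\Gamma$, together with a $\Gamma$-equivariant isomorphism $\phi:\calR_{I'}\otimes_\phi M_I\to M_{I'}$. The successive Frobenius pullbacks of a patch glue to a $(\phi,\Gamma)$-module over $[a,1)$, and this gives an equivalence of categories.

Let $\Bt_J\supset\calR_J$ be the Banach ring of periods attached to $J$ (see \cite{B02} and \cite{FF}), with scalars extended to $E$. If $J$ is close enough to $1$, then $\Bt_J\otimes D(V)_J=\Bt_J\otimes V$, compatibly with $\phi$ and $G$. The structure sheaf of the Fargues--Fontaine curve has $H^0=\Qp$ and $H^1=0$ (see \cite{FF}), which means that
\begin{equation}\label{ff}
0\to E\to\Bt_J\xrightarrow{\ \phi-1\ }\Bt_{I'}\to0
\end{equation}
is exact. It is strict by the open mapping theorem.

\begin{lemm}\label{cont}
Let $D_j$ be given by patch structures $(\gamma_j,\phi_j)$ on the module $D(V)_J$ which converge to $(\gamma,\phi)$. Then $D_j=D(V_j)$ for $j$ large, and $V_j\to V$.
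\end{lemm}

\begin{proof}
In a basis of $V$, the matrix $P_j\in\GL_d(\Bt_{I'})$ of $\phi_j$ tends to $1$. By \eqref{ff}, we can write $P_j-1=Y-\phi(Y)$ with $|Y|_J\leq C|P_j-1|_{I'}$, and then $(1+Y)^{-1}P_j\phi(1+Y)=1+O(|P_j-1|^2)$. Iterating, we find $Z_j\to1$ in $\GL_d(\Bt_J)$ with $P_j\phi(Z_j)=Z_j$. The columns of $Z_j$ glue to a $\phi$-invariant basis of $\Bt^\dagger_{\mathrm{rig}}\otimes D_j$. Hence $D_j$ is \'etale and $V_j$ is the span of this basis (see \cite{B08}). The actions of $\Gamma$ converge uniformly, since $\|\gamma_j^n-\gamma^n\|\leq\|\gamma_j-\gamma\|$ for a $\Gamma$-invariant norm and $j$ large. The matrices of $G$ in the bases $Z_j$ therefore converge uniformly to those of $V$.
\end{proof}

\begin{lemm}\label{almost}
If there are $f_j\in D(V)_J$ with $|f_j|_J$ bounded away from $0$, such that $(\gamma-1)f_j\to0$ on $J$ and $(\phi-1)f_j\to0$ on $I'$, then $V^G\neq0$.
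\end{lemm}

\begin{proof}
By \eqref{ff}, there are $v_j\in V$ with $f_j-v_j\to0$. They are bounded away from $0$, and $g(v_j)-v_j\to0$ for all $g\in G$. A limit point of the lines $Ev_j$ is fixed pointwise by $G$.
\end{proof}

\section{A criterion for being trianguline}

The next result shows that in rank $2$, a triangulation can be detected on a single annulus.

\begin{prop}\label{crit}
Let $D$ be a $(\phi,\Gamma)$-module of rank $2$, let $I$ be regular, and let $\delta$ be a character of $\Gamma$. Then $D$ is trianguline in each of the following cases:
\begin{enumerate}
\item $\calR_I(\delta)$ is a direct summand of the $\Gamma$-module $D_I$, and the weight of $\delta$ is congruent modulo $\ZZ$ to a Sen weight of $D$;
\item $D_I\simeq\calR_I(\delta)^2$.
\end{enumerate}
\end{prop}

\begin{proof}
We can assume that $\delta=1$. Let $I_n=I^{1/p^n}$ and $J_n=J^{1/p^n}$. For a $(\phi,\Gamma)$-module $M$, put
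\[ W(M)=\varinjlim M_{I_n}^\Gamma\quad\text{and}\quad Z(M)=\varinjlim M_{J_n}^\Gamma, \]
where the transition maps are given by $\phi$. These spaces have dimension at most the rank of $M$, and $W(tM)=W(M)$. Restriction to the two ends of $J_n$ gives two injections $i_0,i_1:Z(M)\to W(M)$.

If $w\in M_{I_{n+1}}^\Gamma$, then the patch $M_{J_n}\oplus\calR_{J_n}e$, with $\gamma(e)=e$ and $\phi(e)=e+w$, defines an extension of $\calR$ by $M$. Its class does not change if we replace $n$ by $n+1$ and $w$ by $\phi(w)$. We get a linear map $\iota_M:W(M)\to H^1(M)$ which is functorial in $M$. If $\iota_M(w)=0$, then subtracting a splitting from $e$ shows that $w\in(i_0-i_1)Z(M)$.

Suppose now that $D$ is not trianguline, and let $M$ be one of the modules $t^nD$ or $(t^nD)^*(1)$, with $n\in\ZZ$. Then $M$ remains irreducible over every finite extension of $E$, and $W(M)\neq0$. By Liu's duality theorem and Euler characteristic formula \cite{Liu}, we have $H^0(M)=H^2(M)=0$ and $\dim H^1(M)=2$, and the cup product $H^1(M)\times H^1(M^*(1))\to E$ is perfect.

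\emph{The map $\iota_M$ is not zero.} Otherwise $i_0-i_1$ is surjective, so that $i_0$ and $i_1$ are bijective. After enlarging $E$, there is then $z\neq0$ with $i_0(z)=c\,i_1(z)$ for some $c\in E^\times$. It glues to an eigenvector of $\phi$ and $\Gamma$ in $M$, which is absurd.

Let $H^1_s(M)$ be the space of classes whose extension splits $\Gamma$-equivariantly over $I_n$ for $n$ large. It contains the image of $\iota_M$.

\emph{We have $\dim H^1_s(M)\leq1$.} Indeed, if $M_c$ is the extension given by $c\in H^1_s(M)$, then $W(M_c^*(1))\to W(M^*(1))$ is onto. By functoriality, the image of $\iota_{M^*(1)}$ lifts to $H^1(M_c^*(1))$. It is therefore killed by the connecting map, which is the cup product with $c$ up to sign. Thus $H^1_s(M)$ is orthogonal to a nonzero subspace.

In case (2), we have $\dim W(D)=2$, so $\iota_D$ is not injective and $Z(D)\neq0$. Dividing a nonzero element of $D_{J_n}^\Gamma$ by the largest possible power of $t$, we see that $D$ has an integer Sen weight. The same holds by assumption in case (1). We can therefore choose $M=t^nD$ such that $0$ is a Sen weight of $t^{-1}M$. Then $H^0(t^{-1}M/M)=\mathrm{D}_{\mathrm{Sen}}(t^{-1}M)^\Gamma$ is not zero, so that $H^1(M)\to H^1(t^{-1}M)$ has a nonzero kernel. This kernel lies in $H^1_s(M)$, because $t$ is a unit on $I_n$. It does not contain the image of $\iota_M$, because $\iota_{t^{-1}M}\neq0$. Hence $\dim H^1_s(M)\geq2$, a contradiction.
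\end{proof}

\section{Interlude: small divisors on an annulus}

Let $I$ be regular. To \emph{shrink} $I$ is to replace it by a regular interval contained in its interior. On $I$, the function $t$ is a constant multiple of $X^mu$, where $m$ is a power of $p$ and $|u-1|_I<1$. On $I'$, the integer $m$ is replaced by $pm$. Let $\lambda=t(1+X)/X$ and $\theta=\lambda^{-1}\nabla$, so that $\theta=Xd/dX$ on $\calR_I$ and $1/\lambda=m+\theta(u)/u$. If $b\in\Zp$, we get the identity of operators
\begin{equation}\label{conj}
\nabla+b=\lambda u^{-b}(\theta+mb)u^b .
\end{equation}
We define $\ell=\ell_I:\calR_I\to E$ by $\ell(f)=m^{-1}\res(f\,dt/t)$, which is $m^{-1}$ times the constant term of $f/\lambda$. This form is $\Gamma$-invariant and $\ell(1)=1$.

From now on, $N$ runs through an infinite set of large integers. A sequence indexed by $N$ is \emph{moderate} if its norm is $O(p^{CN})$ for some $C$, and \emph{negligible} if its norm is $O(p^{-CN})$ for every $C$. The intervals and the field $E$ do not depend on $N$.

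If $K=[a,b]$ and $0<\sigma\leq1$, let $K^\sigma=[a\exp(\sigma),b\exp(-\sigma)]$. We say that a sequence of operators $T_N$ is \emph{tamely invertible} on a class of sections if there is a constant $C$ with the following property. For all $K\subset I$, all $\sigma$ with $K^\sigma\neq\varnothing$, and all $F$ over $K$ in that class, there is $Y$ over $K^\sigma$ such that
\[ T_NY=F\quad\text{and}\quad|Y|_{K^\sigma}\leq p^{CN}\exp(C/\sigma)\,|F|_K. \]
We write $|n|_\infty$ for the usual absolute value of an integer.

\begin{lemm}\label{div}
Let $b=b_N$ be a sequence in $\Zp$.
\begin{enumerate}
\item If $|n+mb|\geq p^{-N-1}\exp(-|n|_\infty^{1/2})$ for all $n\in\ZZ$, then $\nabla+b$ is injective, and tamely invertible on all functions.
\item If $b=0$ or $b=\pm p^{N^2}/2$, then $\nabla+b$ is tamely invertible on $\ker\ell$, with solutions in $\ker\ell$.
\end{enumerate}
\end{lemm}

\begin{proof}
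By \eqref{conj}, solving $(\nabla+b)Y=F$ amounts to dividing the coefficient of $X^n$ in $u^bF/\lambda$ by $n+mb$. Passing from $K$ to $K^\sigma$ gains a factor $\exp(-\sigma|n|_\infty)$, and $|n|_\infty^{1/2}-\sigma|n|_\infty\leq1/(4\sigma)$. This proves (1).

In case (2), we have $|n+mb|\geq1/(3|n|_\infty)$ for $n\neq0$. This is clear unless $b\neq0$ and $mp^{N^2}$ divides $n$, and then $2(n+mb)$ is an odd integer of size at most $3|n|_\infty$. If $\ell(F)=0$, then the constant term of $u^bF/\lambda$ is that of $(u^b-1)F/\lambda$. It is $O(|b|\,|F|_K)$, so it can be divided by $mb$ with a bounded loss. Finally $b\,\ell(Y)=\ell(F)=0$, and if $b=0$ we subtract $\ell(Y)$ from $Y$.
\end{proof}

We use three results on differential modules, which can be found in \cite{Ked}.
\begin{enumerate}
\item[(D1)] The logarithms of the subsidiary radii are continuous and piecewise affine in $\log\rho$, and the number of radii equal to $\rho$ is $\dim\Sol_\rho$ (theorems 11.3.2 and 11.9.2).
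\item[(D2)] Consider a module of rank $2$ on an open annulus, with radii $\rho$ and $R(\rho)<\rho$, where $\log R$ is affine in $\log\rho$. It is uniquely the direct sum of two modules of rank $1$ with these radii (\S12.4). The same holds at a single radius, over the completion of $E(X)$ for $|\cdot|_\rho$ (theorem 10.6.2).
\item[(D3)] Consider a module on an open annulus which is solvable at every radius, so that $\zeta\in\mu_{p^\infty}$ acts on it, over $X\mapsto\zeta X$, by Taylor series. Suppose that on some closed subannulus of positive width it has, for all large $N$, a basis $(v_i)$ such that $\zeta(v_i)=\zeta^{A_i}v_i$ for $\zeta\in\mu_{p^N}$. Suppose also that the change of basis and its inverse are moderate, and that the $A_i\in\Zp$ are independent of $N$ and congruent to each other modulo $\ZZ$. Then in some basis the matrix of $\theta$ is constant, with a single eigenvalue, which lies in $\Zp$. In rank $1$, solvability alone gives this conclusion. (This is a case of the $p$-adic Fuchs theorem of \cite{CM}; see theorems 13.5.5 and 13.6.1, and \cite[\S3.4]{Ked15}.)
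\end{enumerate}

We write $\ad D$ for the endomorphisms of $D$ of trace zero.

\begin{defi}
Let $D$ have rank $2$ and let $I$ be regular. A \emph{model} of $D$ on $I$ is a sequence $(\gamma_N,H_N)$ of the following kind. The map $\gamma_N$ defines a semilinear action of $\Gamma$ on the module $D_I$, it agrees with $\gamma$ on $\det D_I$, and $\gamma_N-\gamma$ is negligible. The element $H_N\in\ad D_I$ commutes with $\gamma_N$. In addition:
\begin{enumerate}
\item[(M1)] $(D_I,\gamma_N)$ has a direct summand $\calR_I(\delta_N)$, where the weight of $\delta_N$ lies in $\Zp$;
\item[(M2)] either $H_N$ is moderate and $H_N^2=1$, or $H_N$ has a nonzero limit;
\item[(M3)] $\gamma_N-1$ is tamely invertible on the sections $F$ of $\ad D$ such that $\ell(\tr(H_NF))=0$, and the same holds on $I'$ for the pullback $(\gamma'_N,H'_N)$ of $(\gamma_N,H_N)$ by $\phi$.
\end{enumerate}
\end{defi}

\begin{prop}\label{model}
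Let $D$ be a $(\phi,\Gamma)$-module of rank $2$ which is not trianguline, and such that $\Sol_\rho(D)\neq0$ for $\rho$ close to $1$. Then $D$ has a model on some regular interval, which can be taken arbitrarily close to $1$.
\end{prop}

\begin{proof}
We only consider radii larger than a given bound. By \eqref{xi}, it is enough in (M3) to invert the operator $\nabla_N$ attached to $\gamma_N$.

\emph{Step 1: the case where $D$ is solvable on no interval.} By (D1), we can choose $I$ such that (D2) applies on neighbourhoods of both $I$ and $I'$. Then $D_I=L_1\oplus L_2$, where $L_1$ is solvable and $L_2$ is solvable at no radius. By uniqueness this decomposition is stable under $\Gamma$. By (D3), $L_1$ has a basis $v$ with $\theta v=av$ and $a\in\Zp$. Write $a=mb+n$ with $b\in\Zp$ and $n\in\ZZ$. The vector $X^{-n}u^bv$ spans the kernel of $\nabla-b$ on $L_1$, so $L_1=\calR_I(\delta)$ with $\delta$ of weight $b$. In particular, the pullback of $L_1$ to $I'$ is solvable, and that of $L_2$ is not. We take $\gamma_N=\gamma$, and $H_N=1$ on $L_1$ and $-1$ on $L_2$.

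We have $\ad D_I=\calR_IH_N\oplus L\oplus L^{-1}$ with $L=L_1\otimes L_2^{-1}$, and lemma \ref{div} deals with the first summand. Applying (D2) to extensions of the trivial module by $L$, we see that $\nabla$ is bijective on $L$ over an open annulus containing $I$, and also over the completion of $E(X)$ at each endpoint of $I$. At the endpoints its inverse is bounded, by the open mapping theorem. If $w$ is a basis of $L$, then $|\nabla^{-1}(X^nw)|_\rho\leq C\rho^n$ at both endpoints, and hence for all $\rho\in I$ by convexity. So $\nabla^{-1}$ is bounded by $C$ on every subinterval of $I$. The same argument applies to $L^{-1}$, and on $I'$.

\emph{Step 2: approximate eigenvectors.} Assume from now on that $D$ is solvable on a neighbourhood of a regular interval $I$. By \cite{DR}, the operator $\binom{\theta}{n}$ has norm $O(1+n)$ on $D_I$. If $f=\sum f_n\binom{z}{n}$ is a locally analytic function on $\Zp$, we can therefore put $f(\theta)=\sum f_n\binom{\theta}{n}$, and $f\mapsto f(\theta)$ is a ring homomorphism. If $f$ is analytic and bounded by $1$ on every closed disc of radius $p^{-h}$ centred in $\Zp$, then $|f_n|\leq|\lfloor n/p^h\rfloor!|$ by Amice's theorem \cite{Ami}, so that
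\begin{equation}\label{calc}
\|f(\theta)\|\leq Cp^h.
\end{equation}
Let $\pi_{A,N}$ be the projector attached to the characteristic function of $A+p^N\Zp$. Its image is the space where $\mu_{p^N}$ acts by $\zeta\mapsto\zeta^A$, since $\zeta$ acts by $\zeta^\theta$. These projectors thus define a $\ZZ/p^N\ZZ$-grading, which is compatible with products and exterior products, and for which $X$ has degree $1$.

By (D3), there is a basis $e_1,e_2$ of $D_I$ such that $\theta(e_1\wedge e_2)=c\,e_1\wedge e_2$ with $c\in\Zp$. Each $\pi_{A,N}$ is a sum of projectors of level $N+1$. By induction on $N$, we find $A_1,A_2\in\Zp$ such that for every $N$,
\[ \pi_{A_1,N}(e_1)\wedge\pi_{A_2,N}(e_2)=g_N\,e_1\wedge e_2, \]
where the constant term of $g_N$ has absolute value at least $1$. The function $g_N$ is homogeneous, hence a series in $X^{p^N}$, and it is moderate. After shrinking $I$, its nonconstant part is negligible. Then $v_1=\pi_{A_1,N}(e_1)$ and $v_2=g_N^{-1}\pi_{A_2,N}(e_2)$ form a basis, with a moderate change of basis of determinant $1$, and $v_i$ has degree $A_i$. Let $\alpha=A_1-A_2$.

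\emph{Step 3: the case $\alpha\in\ZZ$.} By (D3), there is a basis in which $\theta$ has matrix $a+Q$, with $a\in\Zp$ and $Q$ constant and nilpotent. Write $a=mb+n$ as above. After the change of basis $X^{-n}u^{b+Q/m}$, the matrix of $\nabla$ is $b+Q/m$. The $E$-span of this basis is the generalized kernel of $\nabla-b$, because $1\notin\nabla\calR_I$. It is therefore stable under $\Gamma$, so the matrix $B$ of $\gamma$ is constant. We can take $B$ upper triangular. It is not scalar, by proposition \ref{crit}(2).

Let $\beta=p^{N^2}/4$, let $\gamma_N$ have matrix $B_N=B\cdot\diag(\diam{\chi(\gamma)}^\beta,\diam{\chi(\gamma)}^{-\beta})$, and let $H_N$ be the trace zero part of $B_N$. The diagonal characters of $B_N$ have the distinct weights $b\pm\beta$, which gives (M1), and (M2) is clear. For (M3), we write $\ad D_I=\mathfrak{sl}_2(E)\oplus(\mathfrak{sl}_2(E)\otimes\ker\ell)$. On the first summand, $\gamma_N-1$ has rank $2$, as does its limit, and its image is the orthogonal of $H_N$. It therefore has a bounded right inverse there. On the second summand, $\nabla_N$ is triangular, with diagonal entries $\nabla$ and $\nabla\pm2\beta$ and with bounded constants off the diagonal. We apply lemma \ref{div}(2) three times. The same argument works on $I'$.

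\emph{Step 4: the case $\alpha\notin\ZZ$.} The representative of $\alpha$ modulo $p^N$ of smallest size changes infinitely often, and when it differs from the previous one its size exceeds $p^{N-1}/2$. We only keep these values of $N$. For them,
\begin{equation}\label{good}
n\equiv\pm\alpha\bmod p^N\quad\Longrightarrow\quad|n|_\infty>p^{N-1}/2.
\end{equation}
The matrix of $\theta$ in the basis $v_1,v_2$ is moderate, with diagonal entries of degree $0$ and other entries of degree $\pm\alpha$. After shrinking $I$, we conclude that $(\theta-a_i)v_i$ is negligible, where the $a_i\in E$ depend on $N$ and $a_1+a_2=c$.

If the distance $\tau$ from $a_1$ to $\Zp$ is not zero, then \eqref{calc} gives $\|(\theta-a_1)^{-1}\|\leq C\max(1,\tau^{-2})$. As $1/|v_1|_I$ is moderate, $\tau$ is negligible. We can thus assume that $a_1,a_2\in\Zp$. We then have $a_i\equiv A_i\bmod p^N$. If not, the function $f$ equal to $1/(z-a_i)$ on $A_i+p^N\Zp$ and to $0$ elsewhere would give a moderate operator, and $v_i=f(\theta)(\theta-a_i)v_i$ would be negligible.

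Write $a_i=mb_i+n_i$ with $0\leq n_i<m$, and put $w_i=X^{-n_i}u^{b_i}v_i$. Then $(\nabla-b_i)w_i$ is negligible. The vector $w_1\wedge w_2$ spans the kernel of $\nabla-b_1-b_2$ on $\det D_I$, so $\Gamma$ acts on it by a character $\delta_0$ of weight $b_1+b_2$. Keeping the $w_i$ and $b_1+b_2$ fixed, we change $b_1$ and $b_2$ by multiples of $p^{N^2}$ so that
\[ b:=b_1-b_2=q+p^{N^2}/2\quad\text{with}\quad q\in\ZZ,\ 0\leq q<p^{N^2}. \]
If $|n|_\infty\leq p^{N-1}/2-m$, then $|n+mb|\geq p^{-N}$ by \eqref{good}. For the other $n$, we use that $2(n+mb)$ is an odd integer of size at most $2|n|_\infty+3mp^{N^2}$, which is less than $\exp(|n|_\infty^{1/2})$ for $N$ large. Hence $|n+mb|\geq p^{-N}\exp(-|n|_\infty^{1/2})$ for all $n$. Lemma \ref{div}(1) applies to $\pm b$ on $I$. It also applies on $I'$, because $|n+pmb|=1$ when $p\nmid n$.

Let $(U_{ij})$ be the matrix of $\gamma$ in the basis $w_1,w_2$. Since $\gamma$ commutes with $\nabla$, the functions $(\nabla+b_i-b_j)U_{ij}$ are negligible. By lemma \ref{div}, after shrinking $I$, this matrix differs negligibly from a constant matrix $\diag(c_1,c_2)$. Applying $\gamma^k=\exp(\log\chi(\gamma^k)\nabla)$ to $w_1$ shows that $c_1^k-\diam{\chi(\gamma)}^{kb_1}$ is negligible. There is therefore a character $\delta_1$, the product of $\diam{\chi}^{b_1}$ and a character of order dividing $k$, such that $\delta_1(\gamma)-c_1$ is negligible. We put $\delta_2=\delta_0/\delta_1$, we define $\gamma_N$ by $\gamma_N(w_i)=\delta_i(\gamma)w_i$, and we take $H_N=\diag(1,-1)$ in this basis. Then $\gamma_N-\gamma$ is negligible, (M1) and (M2) hold, and (M3) follows from lemma \ref{div}.
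\end{proof}

\section{Perturbing the action of $\Gamma$}

We now turn models into Galois representations. Let $\nu$ be the unramified quadratic character of $G$. Throughout this section, $V$ is a two-dimensional representation which is not trianguline, $D=D(V)$, and the Sen weights of $V$ are $\kappa\in\Zp$ and $\kappa'$. By (M3), there is one linear obstruction at each end of $J$. We first show that these two obstructions can be removed independently.

\begin{lemm}\label{trans}
Suppose that $V\not\simeq V\otimes\nu$ and that $D$ has a model on $I$. Then there are moderate elements of $t\cdot\ad D_J$ whose images under
\[ F\mapsto\big(\ell_I(\tr(H_NF)),\ \ell_{I'}(\tr(H'_NF))\big) \]
are $(1,0)$ and $(0,1)$.
\end{lemm}

\begin{proof}
If not, then along a subsequence there are $x,y\in E$, depending on $N$, such that $\max(|x|,|y|)=1$ and the linear form
\[ F\mapsto x\res_I(\tr(H_NF)\,dX)-y\res_{I'}(\tr(H'_NF)\,dX) \]
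on $\ad D_J$ is negligible. Let $J=[\rho_0,\rho_1]$. In a fixed basis of $\ad D_J$, write $xH_N=\sum a_nX^n$ and $yH'_N=\sum a'_nX^n$. We evaluate the form on $X^{-n-1}$ times the dual basis, and find a negligible $\eta$ such that
\[ |a_n-a'_n|\rho_0^n\leq\eta\quad(n\geq0),\qquad|a_n-a'_n|\rho_1^n\leq\eta\quad(n<0). \]

Suppose first that $H_N\to H\neq0$. We can assume that $(x,y)$ converges. In the limit the two series coincide, and define a nonzero $f\in\ad D_J$ which equals $xH$ on $I$ and $y\phi(H)$ on $I'$. Hence $xy\neq0$, and $f$ glues to a $\Gamma$-invariant element of $\ad D$ with $\phi(f)=(x/y)f$. If $f$ is nilpotent, its kernel gives a triangulation. Otherwise $\det f$ is a nonzero constant, so $x/y=\pm1$, and $f$ is a nonscalar endomorphism of $V$ or an isomorphism $V\simeq V\otimes\nu$. All of these are excluded.

Suppose now that $H_N$ is moderate and $H_N^2=1$. The series
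\[ f=\sum_{n<0}a_nX^n+\sum_{n\geq0}a'_nX^n \]
is a moderate element of $\ad D_J$. The difference $f-xH_N$ is moderate on $I$ and negligible at $\rho_0$. By convexity, it is negligible after shrinking $I$, and likewise $f-yH'_N$ is then negligible on $I'$. It follows that $(\gamma-1)f$ is negligible at both ends of $J$, hence on $J$. The scalar function $f^2$ differs negligibly from $x^2$ on $I$ and from $y^2$ on $I'$. Looking at its constant term, we see that $x^2-y^2$ is negligible. Thus $|x|=1$, the norm of $f$ is bounded away from $0$, and along a subsequence one of $\phi(f)\pm f$ is negligible. By lemma \ref{almost}, either $\ad V$ or $\ad V\otimes\nu$ has nonzero invariants, which is again excluded.
\end{proof}

\begin{prop}\label{newton}
Suppose that $V\not\simeq V\otimes\nu$, and that $D$ has a model on an interval $I$ close enough to $1$. Let $\eps_N\in\Zp$ be negligible. Then there are representations $V_N\to V$ with Sen weights $\kappa+\eps_N$ and $\kappa'-\eps_N$ such that, after shrinking $I$, the $\Gamma$-module $D(V_N)_I$ is isomorphic to $(D_I,\gamma_N)$.
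\end{prop}

\begin{proof}
We first adjust the Sen weights. The module $D_J/t$ has a $\Gamma$-stable line of weight $\kappa$. If $\nabla$ is not scalar on it, this line is $\ker(\nabla-\kappa)$. If $\nabla$ is scalar, the line comes from Hilbert 90 applied to the twist by $\diam{\chi}^{-\kappa}$, provided that $J$ is close enough to $1$. Choose a basis of $D_J$ whose first vector lifts a generator of this line, and put
\[ \gamma^{(0)}=\diag(\diam{\chi(\gamma)}^{\eps_N},\diam{\chi(\gamma)}^{-\eps_N})\circ\gamma. \]
This action has the required weights, and we will not change it modulo $t$.

Let $K_0=I$ and $K_{i+1}=K_i^{\sigma_i}$, where $\sigma_i=\sigma/(i+1)^2$ and $\sigma$ is small enough for $K_\infty=\bigcap K_i$ to have positive length. We construct actions $\gamma^{(i)}$ on $D_J$, and automorphisms $g_i$ of $D_{K_i}$ and $g'_i$ of $D_{K'_i}$, starting with $g_0=g'_0=1$, such that
\[ g_i^{-1}\gamma^{(i)}g_i=\exp(F_i)\gamma_N\quad\text{and}\quad(g'_i)^{-1}\gamma^{(i)}g'_i=\exp(F'_i)\gamma'_N. \]
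All these actions agree on the determinant, so $F_i$ and $F'_i$ have trace zero. Let $\eta_i$ be the larger of their norms. Then $\eta_0$ is negligible.

At step $i$, we choose $T_i$ in the $E$-span of the two elements of lemma \ref{trans} such that
\[ \ell_I\big(\tr(H_N(F_i+g_i^{-1}T_ig_i))\big)=0, \]
and such that the similar equation holds on $I'$. As long as $g_i-1$ and $g'_i-1$ satisfy a negligible bound independent of $i$, the matrix of this linear system is close to the identity, so $T_i$ exists and $|T_i|_J\leq p^{CN}\eta_i$. By (M3), there is $Y_i$ over $K_{i+1}$ with
\[ \gamma_N(Y_i)-Y_i=-F_i-g_i^{-1}T_ig_i, \]
and there is a similar $Y'_i$. We put $\gamma^{(i+1)}=\exp(T_i)\gamma^{(i)}$, $g_{i+1}=g_i\exp(Y_i)$ and $g'_{i+1}=g'_i\exp(Y'_i)$. Then
\[ \exp(F_{i+1})=\exp(-Y_i)\exp(g_i^{-1}T_ig_i)\exp(F_i)\exp(\gamma_N(Y_i)), \]
and the terms of order one cancel. For a suitable $C$ and $\Lambda_i=p^{CN}\exp(C(i+1)^2)$, the norms of $T_i$, $Y_i$ and $Y'_i$ are therefore at most $\Lambda_i\eta_i$, and $\eta_{i+1}\leq\Lambda_i^2\eta_i^2$.

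The product $\Lambda=\prod_{i\geq0}\Lambda_i^{2^{-i}}$ is moderate. By induction, $\eta_i\leq(\Lambda\eta_0)^{2^i}$ and $\Lambda_i\eta_i\leq(\Lambda^2\eta_0)^{2^i}$. Since $\Lambda^2\eta_0$ is negligible, the required bound on $g_i-1$ and $g'_i-1$ holds at every step if $N$ is large, and the process converges.

In the limit we get an action $\gamma^{(\infty)}$ on $D_J$ which is congruent to $\gamma^{(0)}$ modulo $t$. We also get $g$ and $g'$ which conjugate it to $\gamma_N$ on $K_\infty$ and to $\gamma'_N$ on $K'_\infty$. The differences $\gamma^{(\infty)}-\gamma$, $g-1$ and $g'-1$ are negligible. Since $\phi\gamma_N=\gamma'_N\phi$, the map $g'\phi g^{-1}$ commutes with $\gamma^{(\infty)}$. After replacing $I$ by $K_\infty$, we have a sequence of patches converging to $D_J$, and lemma \ref{cont} gives the $V_N$.
\end{proof}

For dihedral representations the two obstructions are not independent. There is instead an explicit deformation, in which the Sen weights provide the missing parameter.

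\begin{prop}\label{induced}
Suppose that $V\simeq V\otimes\nu$ and that $\Sol_\rho(D)\neq0$ for $\rho$ close to $1$. Then $V$ is a limit of trianguline representations $V_j\simeq V_j\otimes\nu$ whose Sen weights are congruent to those of $V$ modulo $\Zp$.
\end{prop}

\begin{proof}
There is an endomorphism $H$ of $D$ which commutes with $\Gamma$, anticommutes with $\phi$, and satisfies $H^2=1$. Its eigenspaces $L_+$ and $L_-$ are $\Gamma$-stable lines. By (D1), one of them, say $L_+$, is solvable on a neighbourhood of a regular interval $I$. As in step 1 of proposition \ref{model}, we have $L_{+,I}=\calR_I(\delta)$, where $\delta$ has weight $b\in\Zp$.

Let $c=(1-p)/(1+p)$ and $h=1+m(c-1)\lambda\in1+t\calR_J$. We have $\ell_I(h)=c$ and $\ell_{I'}(h)=1+(c-1)/p=-c$. By lemma \ref{div} and \eqref{xi}, after shrinking $I$, we can write $h=c+(\gamma-1)z$ on $I$ and $h=-c+(\gamma-1)z'$ on $I'$. For small $\eps\in\Zp$, let $s=\eps\log\chi(\gamma)$ and put
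\[ \gamma_\eps=\exp(shH)\gamma,\qquad\phi_\eps=\exp(-sz'H)\,\phi\,\exp(szH). \]
The map $\exp(szH)$ carries $\gamma_\eps$ to $\exp(scH)\gamma$ on $I$, and $\exp(sz'H)$ carries it to $\exp(-scH)\gamma$ on $I'$. Since $\phi H=-H\phi$, the pair $(\gamma_\eps,\phi_\eps)$ is a patch. By lemma \ref{cont} it defines a representation $V_\eps$, which tends to $V$ as $\eps\to0$, and $H$ shows that $V_\eps\simeq V_\eps\otimes\nu$.

The Sen weights of $V_\eps$ are $\kappa\pm\eps$ and $\kappa'\mp\eps$, for a fixed sign, and the summand $L_{+,I}$ now has weight $b+c\eps$. Since $c\neq\pm1$ and $\ZZ$ is dense in $\Zp$, there are arbitrarily small $\eps$ such that $b+c\eps\equiv\kappa\pm\eps\bmod\ZZ$. For these $\eps$, the representation $V_\eps$ is trianguline by proposition \ref{crit}.
\end{proof}

\section{Determination of the limit points}

Both theorems follow from the next statement.

\begin{prop}\label{main}
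Let $V$ be a two-dimensional representation with a Sen weight $\kappa\in\Zp$, such that $\Sol_\rho(D(V))\neq0$ for $\rho$ close to $1$. Then $V$ is a limit of trianguline representations whose Sen weights are congruent to those of $V$ modulo $\Zp$.
\end{prop}

\begin{proof}
We can assume that $V$ is not trianguline and, by proposition \ref{induced}, that $V\not\simeq V\otimes\nu$. Take a model as in proposition \ref{model}. Since $\ZZ$ is dense in $\Zp$, there is a negligible $\eps_N\in\Zp$ such that $\kappa+\eps_N$ is congruent modulo $\ZZ$ to the weight of $\delta_N$. The representations $V_N$ of proposition \ref{newton} are then trianguline, by (M1) and proposition \ref{crit}.
\end{proof}

\begin{theo}\label{tri}
A two-dimensional representation is a limit of trianguline representations if and only if it has a twist $V$ such that $0$ is a Sen weight of $V$ and $S_\rho(V)\neq0$ for $\rho$ close to $1$.
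\end{theo}

\begin{proof}
This follows from propositions \ref{nec} and \ref{main}.
\end{proof}

It remains to approximate trianguline representations by crystalline ones. This is essentially known (see \cite{Col}, \cite{K10} and \cite{CGY}), and we give a proof which covers all parameters.

\begin{lemm}\label{fern}
Suppose that $D(V)$ is an extension of $\calR(\delta_2)$ by $\calR(\delta_1)$, where $\delta_i(x)=x^{\kappa_i}$ on $1+p\Zp$, with $\kappa_i\in\Zp$. Then $V$ is a limit of crystalline representations.
\end{lemm}

\begin{proof}
Let $\delta=\delta_1/\delta_2$ and let $c\in H^1(\calR(\delta))$ be the class of the extension. Near $\delta$, on the surface of characters of $\Qp^\times$, the cohomology of the universal module of rank $1$ is computed by a perfect complex whose formation commutes with base change \cite[\S4.4]{KPX}. We choose this complex minimal at $\delta$. Let us say that $c$ is good if it extends along a curve through $\delta$ on which the weight is not locally constant at $\delta$.

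If $H^2(\calR(\delta))=0$, then every class extends to a neighbourhood of $\delta$, and is good. Otherwise, by \cite{Col} and \cite{Liu}, we have $\delta=|x|x^i$ with $i\geq1$, and the complex is $(w_1,w_2):\mathcal{O}^2\to\mathcal{O}$ in degrees $1$ and $2$, where $\delta$ is an isolated common zero of $w_1$ and $w_2$. The class $c=(c_1,c_2)$ extends along the zero locus of $c_1w_1+c_2w_2$. If $c$ is not good, then this locus is the curve of constant weight near $\delta$, and this cannot happen for two independent classes. Every class is thus a limit of good ones, and by lemma \ref{cont} we can assume that $c$ is good.

On the corresponding curve, the weight is finite and open near $\delta$. There are therefore points $\delta^{(j)}\to\delta$ of bounded degree which are equal to $x^{k_j}$ on $\Zp^\times$, with integers $k_j\to+\infty$. We twist the corresponding extensions by crystalline characters tending to $\delta_2$. By lemma \ref{cont}, we get representations $V_j\to V$.

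Let $M_j=\calR(\delta^{(j)})$. The valuation of $\delta^{(j)}(p)$ is bounded, so for $j$ large we have $\dim H^1(M_j)=1$ and $H^0(t^{-k_j}M_j)=0$, whereas $H^0(t^{-k_j}M_j/M_j)\neq0$. The map $H^1(M_j)\to H^1(t^{-k_j}M_j)$ is therefore zero. Hence $D(V_j)[1/t]$ is split, and $V_j$ is crystalline.
\end{proof}

\begin{theo}\label{cris}
A two-dimensional representation $V$ is a limit of crystalline representations if and only if its Sen weights belong to $\Zp$ and $\dim S_\rho(V)=2$ for $\rho$ close to $1$.
\end{theo}

\begin{proof}
The conditions are necessary by proposition \ref{nec}. If they hold, then proposition \ref{main} gives trianguline representations $V_j\to V$ with Sen weights in $\Zp$. Fix $\rho$ close to $1$, and let $\delta$ be one of the two parameters of $V_j$, of weight $\kappa$. On the generic disc we have $|t/t(\xi)-1|<1$. Hence $\calR(\delta)$ has the horizontal section $(t/t(\xi))^{-\kappa}$, on which $\Gamma_1$ acts by $\delta\chi^{-\kappa}$. Since $\nabla$ is surjective on $\calA_\rho$, the module $D(V_j)$ is solvable at $\rho$, and these two characters are the constituents of $\Sol_\rho(D(V_j))$. By lemma \ref{closed}, they are trivial for $j$ large. By lemma \ref{fern}, $V_j$ is then a limit of crystalline representations, and so is $V$.
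\end{proof}

As in \cite{B09}, let $\chi_2=\omega_2\diam{\cdot}_2$ be the Lubin--Tate character of $\Qpp$ for the uniformizer $p$, written as the product of its Teichm\"uller part and its pro-$p$ part.

\begin{coro}\label{dih}
A representation $V=\indpp(\eta)$ is a limit of trianguline representations if and only if it is a twist of $\indpp(\omega_2^r\diam{\cdot}_2^s)$ for some $r\in\ZZ$ and $s\in\Zp$.
\end{coro}

\begin{proof}
The characters $\omega_2^r\diam{\cdot}_2^s$ form the closure of the set of the $\chi_2^h$ with $h\in\ZZ$, and $\indpp(\chi_2^h)$ is crystalline. This gives one implication. Conversely, suppose that $V$ is a limit of trianguline representations. By propositions \ref{nec} and \ref{induced}, it is a limit of trianguline representations $V_j\simeq V_j\otimes\nu$ (if $V$ is trianguline, take $V_j=V$). A twist of $V_j$ has a crystalline period, which we can take to be an eigenvector of $\phi$. The isomorphism with $V_j\otimes\nu$ gives a second one with the opposite eigenvalue, so this twist is crystalline. It is induced from a crystalline character, and therefore $V_j=\indpp(\chi_2^{h_j})\otimes\eta_j$ for some $h_j\in\ZZ$ and some character $\eta_j$ of $G$. Along a subsequence, $\chi_2^{h_j}$ tends to some $\omega_2^r\diam{\cdot}_2^s$. Taking determinants shows that $\eta_j^2$ converges, so $\eta_j$ converges along a further subsequence. The result follows by comparing traces.
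\end{proof}

\end{document}
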